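\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\tG}{\widetilde G}
\newcommand{\tp}{\tilde\pi}
\newcommand{\tf}{\tilde f}
\newcommand{\spl}{\mathbf s}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title{The Shimura lift for unitary groups}
\author{Claude}
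\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the Shimura lift for the metaplectic double cover of a unitary
group in any number of variables. The group is defined over a totally real
field other than $\Q$ and is compact at some real place, and the
representations are integrable discrete series at infinity. The lift is a
conjugate self-dual automorphic representation of $GL_n$. The proof rests on
an identity between the trace formula of the cover and a stable trace formula,
with no endoscopic terms. It follows that holomorphic eigenforms of large
half-integral weight on the associated compact ball quotients have Galois
representations and satisfy the Ramanujan bound at split primes.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we extend Shimura's lift of forms of half-integral weight
\cite{S} to unitary groups. Let $F\ne\Q$ be a totally real field, $E/F$ a
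totally imaginary quadratic extension, and $V$ a hermitian space of dimension
$n\ge2$ which is definite at some real place. (For $n\ge3$ this just says that
$V$ is anisotropic.) The group $G=U(V)$ has a metaplectic double cover
$\tG(\A)$. To a genuine automorphic representation $\tp$ of $\tG(\A)$, regular
enough at infinity, we attach an automorphic representation $\Pi$ of
$GL_n(\A_E)$; see Theorem~\ref{T:main}.

The lift comes from an identity
$$I(f)=2^nJ(\tf).$$
Here $J$ is the trace on the genuine automorphic forms on $\tG(\A)$, and $I$ is
a sum of traces on finitely many linear unitary groups. We now explain the
result and the method in more detail.

\subsection{Forms of half-integral weight on the ball}

Suppose that $V$ has signature $(n-1,1)$ at one real place and is definite at
the others. The automorphic forms on $\tG(\A)$ then include holomorphic forms
of weight $k\in\frac12+\Z$ on compact quotients of the complex ball of
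dimension $n-1$. When $k>2n-2$, such a form generates an integrable discrete
series whose Harish-Chandra parameter has successive differences
$$(1,\dots,1,\;k-n+1).$$
An eigenform lifts to a representation $\Pi$ whose parameter at that place has
differences $(2,\dots,2,\;2k-2n+2)$. For $n=2$ this is the familiar passage from
weight $k$ to weight $2k-1$. Through $\Pi$, the eigenform acquires an
$n$-dimensional Galois representation, and its Hecke eigenvalues at the good
split primes satisfy the Ramanujan bound.

\subsection{Earlier work}

Lifts from covering groups to linear groups are expected in general; see
\cite{GGW} for the conjectures and their history. Theta series give them for
$\widetilde{SL}_2$ \cite{S,W1} and for $\widetilde{Sp}_{2n}$ \cite{GI}. The trace
formula gives them for covers of $GL_2$ \cite{F} and, under local hypotheses,
of $GL_n$ \cite{KP2,FK}. All these groups are split.

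The Weil representation cannot be used in the same way for unitary groups,
since it splits over $SU(V)$. Jalal \cite{J} computed the half-integral weight
multiplier system on $SU(2,1)$, and Hill \cite{Hi} studied fractional weights
on $SU(d,1)$. Adams and Herb \cite{AH} lifted characters over $\R$. As far as we
know, no global lift has been published for the cover of a unitary group in
three or more variables.

Several of our tools come from these works. Conjugacy classes are matched by
squaring, as in \cite{F,KP2}, and our transfer factor is modelled on the sign
introduced in \cite{KP2}. We reduce the fundamental lemma for the cover to
known ones by descent, as is done in \cite{FK} and \cite{Li}. We separate Hecke
eigenvalues with the elementary functions of \cite{FK,L1}.

\subsection{The role of square roots}

Only squares $\gamma=\delta^2$ contribute to $J$. If $E[\gamma]$ is a product of
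$r$ fields, then $\gamma$ has $2^r$ square roots. It also takes $2^r$ endoscopic
characters to pick out the rational classes among the adelic classes stably
conjugate to $\gamma$. The main observation is that these two sets can be
exchanged: changing the square root multiplies the orbital integrals on the
cover by an endoscopic character. Hence $J$ is a sum over $\delta$ of stable
orbital integrals.

\subsection{Limits of the result}

We do not treat isotropic $V$ or $F=\Q$, so the non-compact Picard modular
groups are left open. Nor do we treat archimedean components other than
integrable discrete series. We match $\tp$ and $\Pi$ at the archimedean places
and at the odd unramified split places. This determines $\Pi$, but we prove no
local statement at the other places, and we do not describe the image of the
lift.

\medskip
{\bf Structure of the paper}:

In \S\ref{S:def} we define the transfer factor and the local lift. The known
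results that we use are recalled in \S\ref{S:known}, and the main results are
stated in \S\ref{S:main}. In \S\ref{S:trace} we state four local identities and
derive the trace identity from them. The main results are proved in
\S\ref{S:proof} and the local identities in \S\ref{S:local}.

\medskip
{\bf Notations and background}:

Write $E=F(\sqrt d)$ and $\Gamma=\Gal(\bar F/F)$. Let $\omega$ be the quadratic
character of $E/F$, viewed on $\A^\times$ or on $\Gamma$. Fix a unitary Hecke
character $\mu$ of $E$ which restricts to $\omega$. In local arguments we drop
the index $v$; then $E$ may be $F\times F$. The quadratic Hilbert symbol is
$(\cdot,\cdot)$.

An absolutely simple, simply connected group of type $A$ has a canonical central
extension by $K_2$, whose quadratic form is $1$ on the coroots. Let $B$ be the
associated bilinear form on cocharacters. We use the following facts from
\cite[\S\S2--4, 7, 10]{BD}.
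\begin{itemize}
\item[(B1)] The canonical extension of $SU(X)$ restricts to that of $SU(X')$,
for every non-degenerate subspace $X'\subset X$ of dimension at least two.
\item[(B2)] On a torus, the commutator is the unique bimultiplicative morphism
which over $\bar F$ satisfies $[y(x),y'(x')]=\{x,x'\}^{B(y,y')}$ for all
cocharacters $y,y'$.
\item[(B3)] The Hilbert symbols give local and adelic double covers. The adelic
cover splits over the rational points. The cover of $SL_2(\R)$ is non-trivial.
\end{itemize}

Embed $U(V)$ in $SU(V\oplus E)$ by $g\mapsto(g,\det g^{-1})$, where $E$ carries
the form $x\bar y$. The cover $\tG$ is the pullback. This makes sense for every
hermitian space. At a split place it is a Kazhdan--Patterson cover of $GL_n$.
Let $t$ have coordinates $t_a$ in a maximal torus of $U(V)$, and let $y=(y_a)$ be
a cocharacter of that torus defined over the local field $F$. By (B2),
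\begin{equation}\label{E:comm}
[y(x),t]=\Bigl(x,\ (\det t)^{\sum y_a}\prod_a t_a^{y_a}\Bigr),
\qquad x\in F^\times .
\end{equation}

Fix a lattice in $V$, and let $K_v$ be the stabilizer of its completion. For
almost all $v$ this completion $\Lambda$ is self-dual and the cover splits
uniquely over $SU(\Lambda\oplus\OO_{E_v})$. This gives a splitting $\spl$ over
$K_v$. At every split place $v\nmid2$ the same construction applies to any
self-dual lattice. There we call $\tp_v$ \emph{unramified} if it has a
non-zero vector fixed by the stabilizer of such a lattice.

We put $g^*=\tilde g^2$, where $\tilde g$ is either lift of $g$. This map
commutes with conjugation. If $g$ and $h$ commute, then $(gh)^*=[g,h]g^*h^*$. If
$g$ lies in a subgroup with a splitting $\spl$, then $g^*=\spl(g^2)$.

\section{Definition of the transfer factor and the local lift}\label{S:def}

\subsection{Conjugacy classes}

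Let $F$ be local or global. Let $L_0$ be an \'etale $F$-algebra of degree $n$,
and put
$$L=E\otimes L_0,\qquad T=\{x\in L:x\bar x=1\},\qquad
C(L)=L_0^\times/N_{L/L_0}L^\times .$$
For $c\in C(L)$, let $L_c$ be the space $L$ with the hermitian form
$\Tr_{L/E}(cx\bar y)$. An element $x\in T$ defines $x_c\in U(L_c)$. When
$L=E[x]$, the conjugacy classes in $U(V)$ with the characteristic polynomial of
$x$ are the $x_c$ with $L_c\cong V$, and $T$ is their centralizer. We call
$\delta\in T$ \emph{admissible} if $L=E[\delta^2]$. We identify admissible
elements with the same characteristic polynomial.

Fix a homomorphism $E\to\bar F$. The eigenvalues $x_a$ of $x\in T$ are indexed
by the $\Gamma$-set $\mathrm{Hom}(L_0,\bar F)$, and
\begin{equation}\label{E:galois}
\sigma(x_a)=x_{\sigma a}^{\omega(\sigma)},\qquad \sigma\in\Gamma .
\end{equation}

Let $F$ be local and $\delta$ admissible. Then $T$ centralizes $\delta_c^*$. For
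a genuine function $\tf$ on $\tG$ and a function $f$ on a unitary group $U(V')$
in $n$ variables, put
$$O^*_{\delta,c}(\tf)=\int_{T\backslash G}\tf(g^{-1}\delta_c^*g)\,dg,\qquad
O_{\delta,c}(f)=\int_{T\backslash U(V')}f(g^{-1}\delta_cg)\,dg .$$
These are understood to be zero unless $L_c\cong V$, respectively
$L_c\cong V'$. Their sums over $c$ are denoted $SO^*_\delta(\tf)$ and
$SO_\delta(f)$. We give volume one to the maximal compact subgroup of $T$, to
the groups $K_v$, and to compact real groups.

\subsection{The square of an involution}

\begin{lemma}\label{L:inv}
Let $F$ be local. Let $\eps\in U(V)$ satisfy $\eps^2=1$, with $(-1)$-eigenspace
$V^-$ of dimension $b$. Then $\eps^*=z_b\,\omega(\det V^-)$, where the sign $z_b$
depends only on $b$ and $E/F$.
\end{lemma}

\begin{proof}
For a quaternion algebra $D$, let $z(D)$ be the square of a lift of $-1$ to the
double cover of $SL_1(D)$. We claim that $z(D)=-z(M_2)$ when $D$ is a division
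algebra. Over $\R$ we have $z(M_2)=-1$ by (B3), and $z(D)=1$ because $SU(2)$ is
simply connected. At a finite place $v$, take a global quaternion algebra
ramified exactly at $v$ and at one real place. Since $-1$ is a rational point of
order two, the product of the local signs $z$ is $1$, both for this algebra and
for $M_2$. The claim at $v$ now follows from the real case.

For a hermitian plane $X$ we have $SU(X)=SL_1(D)$, and $D$ splits exactly when
$\omega(-\det X)=1$. Thus $z(D)=z(M_2)\omega(-\det X)$. The $(-1)$-eigenspace of
$(\eps,\det\eps)$ in $V\oplus E$ has determinant $\det V^-$, and it is an
orthogonal sum of $\lceil b/2\rceil$ planes $X_i$. By (B2) the lifts of the
elements $-1\in SU(X_i)$ commute. By (B1) we get
$\eps^*=\prod_i z(M_2)\omega(-\det X_i)$.
\end{proof}

Let $x,\eps\in T$ with $\eps^2=1$, and let $L_c^-$ be the $(-1)$-eigenspace of
$\eps_c$. By (B2) the commutator $[x_c,\eps_c]$ is independent of $c$. Hence
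\begin{equation}\label{E:root}
(x\eps)_c^*=z(x,\eps)\,\omega(\det L_c^-)\,x_c^*,
\end{equation}
with a sign $z(x,\eps)$ independent of $c$. Moreover
$\det L_c^-=N_\eps(c)\det L_1^-$, where $N_\eps$ is the norm to $F$ from the
factor of $L_0$ on which $\eps=-1$.

\subsection{The transfer factor}

Let $\delta$ be admissible. Let $P=\prod P_k$ be the \'etale $F$-algebra
attached to the $\Gamma$-set of unordered pairs $\{a,b\}$ with $a\ne b$; the $P_k$
are fields. The numbers $\delta_a+\delta_b$ define a unit $\zeta$ of $E\otimes P$.
Its norm to $E$ is
$$R(\delta)=\prod_{a<b}(\delta_a+\delta_b).$$
Suppose that $F$ is local. Diagonalize the binary quadratic form
$\Tr_{E\otimes P_k/P_k}(\zeta x^2)$ as $\langle\alpha,\beta\rangle$, and let
$h_k=(\alpha,\beta)_{P_k}$ be its Hasse invariant. We define
\begin{equation}\label{E:Delta}
\Delta(\delta)=|N_{E/F}R(\delta)|^{1/2}\,\mu(R(\delta))\prod_k h_k .
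\end{equation}
For a global admissible $\delta$, Hilbert reciprocity gives
\begin{equation}\label{E:product}
\prod_v\Delta_v(\delta)=1 .
\end{equation}
We say that $f$ \emph{matches} $\tf$ if
$SO_\delta(f)=\Delta(\delta)SO_\delta^*(\tf)$ for all admissible $\delta$.

\subsection{The local lift}\label{S:Sh}

Let $v\nmid2$ be split. A place $w\mid v$ and a basis of a self-dual lattice
identify $G$ with $GL_n(F)$. Let $A$ be the diagonal torus and $A_0=A(\OO)$. For
$a\in A$ put
$$a^\natural=a^*\prod_{i<j}(a_i,a_j).$$
By \eqref{E:comm}, $[a,b]=\prod_{i\ne j}(a_i,b_j)$. So $a\mapsto a^\natural$ is a
homomorphism from $A$ to the centre of $\widetilde A$. It is compatible with the
Weyl group, and $a^\natural=\spl(a^2)$ on $A_0$.

Let $\tp$ be irreducible and genuine. Through $a\mapsto a^\natural$, the group $A$
acts on the $A_0$-fixed vectors in the normalized Jacquet module of $\tp$ along
the upper triangular Borel subgroup. Let $\Exp(\tp)$ be the multiset of
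generalized eigencharacters. They are unramified, so of the form
$\prod|a_i|^{s_i}$, and they lie in one Weyl orbit. For a representation $\pi$ of
$GL_n(F)$ define $\Exp(\pi)$ in the same way, with the usual action of $A$.

If $\tp$ is unramified, then $\Exp(\tp)$ is not empty. We let $\Sh_w(\tp)$ be the
unramified representation of $GL_n(E_w)$ attached to this orbit.

\begin{lemma}\label{L:exp}
If $\tp$ is unramified, some character in $\Exp(\tp)$ satisfies
$\mathrm{Re}\,s_1\le\dots\le\mathrm{Re}\,s_n$.
\end{lemma}

\begin{proof}
Embed $\tp$ in an unramified principal series. By Frobenius reciprocity its
parameter $(s_i)$ lies in $\Exp(\tp)$. Suppose that
$\mathrm{Re}\,s_i>\mathrm{Re}\,s_{i+1}$. The intertwining integral for the
$i$-th simple reflection then converges. It multiplies the normalized spherical
vector by $(1-q^{-1}x)/(1-x)$, where $q$ is the residue cardinality and $|x|<1$
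\cite[\S I.2]{KP1}. So it is injective on $\tp$, and we may exchange $s_i$ and
$s_{i+1}$. Repeating this proves the lemma.
\end{proof}

\section{Results on endoscopy and base change}\label{S:known}

We recall three results about linear groups. Let $F$ be $p$-adic. For a large
integer $m$, let $\UU$ be the set of elements of a unitary group whose
eigenvalues $x$ all satisfy $|x-1|<|p|^m$. It is open, closed and stably
invariant.

\begin{theorem}\label{T:transfer} \cite{W3,N}
Let $H=U(V^+)\times U(V^-)$ be quasi-split, with $\dim V^++\dim V^-=n$. Let
$\phi\in C_c^\infty(U(V))$ be supported in $\UU$. There is
$\phi^H\in C_c^\infty(H)$, supported in $\UU$, such that for every
$u=(u^+,u^-)\in H\cap\UU$ with $n$ distinct eigenvalues,
$$SO_u(\phi^H)=|N_{E/F}R_0|^{1/2}\mu(R_0)\sum_c\omega(\det L_c^-)\,O_{u,c}(\phi).$$
Here $R_0=\prod_{a,b}(u_a^+-u_b^-)$, and $L_c^-$ is the summand of $L_c$
belonging to $u^-$.
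\end{theorem}

This is endoscopic transfer for Lie algebras, moved to the group by the Cayley
transform. The transfer factor is made explicit in \cite[\S3]{X}; ours differs
from it by a constant. For split $E$ the theorem is parabolic descent.

Next let $k$ be a $p$-adic field with $q$ elements in its residue field, and
$k'$ its unramified quadratic extension. We consider four types of unramified
pairs $\mathsf H\subset\mathsf G$ of rank at most $n$, each with a sign $\eta$ and
a weight.
$$\begin{array}{c|c|c|c|c}
\text{type}&\mathsf G&\mathsf H&\eta&\text{weight}\\ \hline
1&GL_{a+b}(k)&GL_a(k)\times GL_b(k)&1&1\\
2&U_{2a}(k)&GL_a(k')&1&1\\
3&U_{a+b}(k)&U_a(k)\times U_b(k)&-1&(-1)^{\val\det L_c^-}\\
4&GL_{2a}(k)&GL_a(k')&-1&(-1)^{\val\det g}
\end{array}$$
In each case the eigenvalues of $u\in\mathsf H$ fall into two groups $u^+_i$ and
$u^-_j$. Let $\mathsf K$ be a hyperspecial subgroup of $\mathsf G$ which meets
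$\mathsf H$ in a hyperspecial subgroup; both have volume one. Let $O_u^{\rm wt}$
be the stable orbital integral of $1_{\mathsf K}$ with the weight inserted. In
type 3 the weight is attached to the class $u_c$. In type 4 it multiplies the
integrand $1_{\mathsf K}(g^{-1}ug)$.

\begin{theorem}\label{T:FL}
Let $p$ be large in terms of $n$. Let $u\in\mathsf H$ be topologically unipotent
and regular in $\mathsf G$, and put $\rho=\val\prod_{i,j}(u_i^+-u_j^-)$. Then
$$O_u^{\rm wt}=(\eta q)^\rho\,SO_u(1_{\mathsf K\cap\mathsf H}).$$
\end{theorem}

Types 1 and 2 are parabolic descent. Type 3 is the theorem of Laumon and Ng\^o
\cite{LN}, carried to characteristic zero in \cite{W4}; the non-elliptic case
follows from the elliptic one by parabolic descent. Type 4 is due to Kazhdan
and Waldspurger \cite{K,W2}.

\begin{theorem}\label{T:BC} \cite{L2,Car}
Let $F\ne\Q$ be totally real, and let $U(V')$ be quasi-split at all finite
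places. Let $\pi$ be a discrete automorphic representation of $U(V')(\A)$.
Assume that $\pi_\infty$ is a discrete series with the infinitesimal character
of a finite-dimensional representation of regular highest weight. Then there is
an isobaric sum $BC(\pi)$ of conjugate self-dual cuspidal representations, on
$GL_n(\A_E)$, which is the base change of $\pi$ at all archimedean and all split
places. It is tempered at all finite places.
\end{theorem}

Labesse \cite[Corollaire 5.3]{L2} gives a sum of discrete representations; his
condition $(*)$ holds because the weight is regular. By regularity, no two
entries of the infinitesimal character differ by $1$, so the summands are
cuspidal \cite{MW}. Each is regular algebraic after a twist by a power of
$\mu$, and so is tempered by \cite[Theorem 1.2]{Car}. See also \cite{Wh}.

\section{Statement of the main results}\label{S:main}

\subsection{The lift}

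Let $v$ be real, and fix $E_v\cong\mathbb C$. We call a genuine discrete series
$\tp_v$ \emph{sufficiently regular} if it is integrable and the coordinates of
its Harish-Chandra parameter $\lambda_v\in\R^n$ differ pairwise by at least $1$.
This holds when $\lambda_v$ is far from the walls. If $V_v$ is definite, it
holds for every irreducible genuine representation.

\begin{theorem}\label{T:main}
Let $F\ne\Q$ be totally real, $E/F$ a totally imaginary quadratic extension,
and $V$ a hermitian space of dimension $n\ge2$, definite at some real place. Let
$\tp$ be a genuine automorphic representation of $\tG(\A)$ whose archimedean
components are sufficiently regular discrete series. Let $\Sigma$ be the set of
split places $v\nmid2$ at which $\tp_v$ is unramified. There is a unique
automorphic representation $\Pi$ of $GL_n(\A_E)$ such that:
\begin{enumerate}
\item $\Pi$ is an isobaric sum of conjugate self-dual cuspidal representations;
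\item for every real $v$ we have $2\lambda_v\in\Z^n$, and $\Pi_v$ has the
parameter $z\mapsto\bigoplus_a(z/\bar z)^{2\lambda_{v,a}}$;
\item $\Pi_w\cong\Sh_w(\tp_v)$ for all $v\in\Sigma$ and $w\mid v$.
\end{enumerate}
\end{theorem}

When $V$ is totally definite, the theorem applies to every genuine automorphic
representation.

\subsection{Some consequences}

Let $\tp$ be as in the theorem.

\begin{corollary}\label{C:ram}
The representation $\tp_v$ is tempered for every $v\in\Sigma$.
\end{corollary}

\begin{corollary}\label{C:gal}
Fix an isomorphism $\bar\Q_\ell\cong\mathbb C$. There is a continuous semisimple
representation $\Gal(\bar E/E)\to GL_n(\bar\Q_\ell)$ with the following property.
For $v\in\Sigma$ prime to $\ell$ and $w\mid v$, it is unramified at $w$, and the
eigenvalues of geometric Frobenius are the Satake parameters of $\Sh_w(\tp_v)$.
\end{corollary}

\section{A trace identity}\label{S:trace}

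\subsection{Comparison of orbital integrals}

The following four propositions are proved in \S\ref{S:local}.

\begin{proposition}\label{P:real}
Let $F=\R$ and $\mu(z)=(z/|z|)^l$, with $l$ odd. Let $\tp$ be a sufficiently
regular discrete series with parameter $\lambda$ and formal degree $\deg\tp$. Put
$\tf(g)=\deg\tp\cdot\overline{\langle\tp(g)x,x\rangle}$, where $x$ is a $K$-finite
unit vector. Then $\varphi(\delta)=\Delta(\delta)SO^*_\delta(\tf)$ vanishes unless
$T$ is compact. For compact $T$ we have
$$\varphi(\delta)=\pm\overline{\tr\xi(\delta)},$$
with a constant sign. Here $\xi$ is the irreducible algebraic representation
with infinitesimal character $2\lambda-l(n-1)/2$. Its highest weight is regular,
and $2\lambda\in\Z^n$.
\end{proposition}

If $K$ is a compact open subgroup with a splitting $\spl$, let $\tilde1_K$ be the
genuine function which is supported on $\pm\spl(K)$ and equals $1$ on $\spl(K)$.

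\begin{proposition}\label{P:unit}
For almost all $v$, the function $1_{K_v}$ matches $\tilde1_{K_v}$.
\end{proposition}

\begin{proposition}\label{P:small}
Let $F$ be $p$-adic and $U(V')$ quasi-split. Every genuine
$\tf\in C_c^\infty(\tG)$ supported over the neighbourhood
$\UU^2=\{u^2:u\in\UU\}$ of $1$ is matched by some $f\in C_c^\infty(U(V'))$.
\end{proposition}

In the setting of \S\ref{S:Sh}, let $A^+$ be the set of $a\in A$ with
$|a_1|<\dots<|a_n|$.

\begin{proposition}\label{P:elem}
For $a\in A^+$ there are matching functions $\tf_a$ and $f_a$ such that, for all
irreducible $\tp$ and $\pi$,
$$\tr\tp(\tf_a)=\sum_{\chi\in\Exp(\tp)}\chi(a),\qquad
\tr\pi(f_a)=\sum_{\chi\in\Exp(\pi\otimes\mu_w^{n-1})}\chi(a).$$
Every element in the support of $f_a$ is conjugate into $aA_0$. Every element in
the support of $\tf_a$ lies over a conjugate of an element of $a^2A_0$.
\end{proposition}

\subsection{Definition of the global distributions $J(\tf)$ and $I(f)$}
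\label{S:IJ}

Let $S$ and $W$ be disjoint finite sets of finite places with the following
properties.
\begin{itemize}
\item $S$ contains the places over $2$, and the primes over $S$ generate the
class group of $E$.
\item $W$ is non-empty and consists of split places.
\item At the finite places outside $S\cup W$, the extension $E/F$ and the
character $\mu$ are unramified, the lattice is self-dual, and
Proposition~\ref{P:unit} holds.
\end{itemize}
Let $\tf=\otimes\tf_v$. Here $\tf_v$ is as in Proposition~\ref{P:real} at the real
places, as in Proposition~\ref{P:small} on $S$, as in Proposition~\ref{P:elem} on
$W$, and equal to $\tilde1_{K_v}$ elsewhere. The quotient
$G(F)\backslash G(\A)$ is compact. So $\tf$ acts on the genuine part of
$L^2(G(F)\backslash\tG(\A))$ by an operator of finite rank. Let $J(\tf)$ be its
trace.

For $v\in S$ fix a space $V'_v$ with quasi-split unitary group, and at the other
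finite places put $V'_v=V_v$. Let $f_v$ be the matching functions given above.
Fix a real place $v_0$. Let $\mathcal V$ be the set of hermitian spaces $V'$ over
$E$ which have these finite completions and are positive definite at all real
places $v\ne v_0$. The signature at $v_0$ is not prescribed. The set $\mathcal V$
is finite, and its members are anisotropic because $F\ne\Q$.

At the real places $v\ne v_0$ let $f_v=\varphi_v$. At $v_0$, for each signature,
let $f_{v_0}$ be the Euler--Poincar\'e function of $\xi_{v_0}$, multiplied by the
sign in Proposition~\ref{P:real}. By \cite{CD} and \cite[\S3]{Ko}, its orbital
integral at each regular class $\delta_c$ is $\varphi_{v_0}(\delta)$. Up to sign,
its trace on $\pi$ is the Euler characteristic of
$H^*(\mathfrak g,K;\pi\otimes\xi_{v_0}^\vee)$. Put $f=\otimes f_v$ and
$$I(f)=\sum_{V'\in\mathcal V}\tr\bigl(f\mid
L^2(U(V')(F)\backslash U(V')(\A))\bigr).$$

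\subsection{Comparison of the distributions}

\begin{theorem}\label{T:trace}
We have $I(f)=2^nJ(\tf)$.
\end{theorem}

\begin{proof}
\emph{Step 1: only squares contribute to $J$.}
The function $\tf_\infty$ is integrable, and it is fixed by convolution with
some function in $C_c^\infty$ \cite[Theorem 1]{HC}. So the kernel
$\sum_\gamma\tf(x^{-1}\gamma y)$ converges absolutely and uniformly on compact
sets. As in \cite{La}, we obtain
$$J(\tf)=\sum_{\{\gamma\}}\int_{G_\gamma(F)\backslash G(\A)}\tf(g^{-1}\gamma g)\,dg .$$
Consider a non-zero term. Because of the support at $W$, the element $\gamma$
has distinct eigenvalues. Put $L=E[\gamma]$, so that $G_\gamma=T$. Integration
over $T(F)\backslash T(\A)$ shows that $[t,\gamma]=1$ for all $t\in T(\A)$.

A place of $L$ of local degree one over $F$ gives a cocharacter of $T$ over
$F_v$, with one coordinate $1$ and the others $0$. By \eqref{E:comm},
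$\gamma\det\gamma$ is a square at that place. By Chebotarev's theorem it is a
square in $L$.

Next, $\det\gamma$ has even valuation at all finite places of $E$, and it is a
square at the places over $S$. So $E(\sqrt{\det\gamma})/E$ is unramified
everywhere and split over $S$. It is therefore trivial. Thus $\gamma=\delta^2$
with $\delta\in L$. We have $(\delta\bar\delta)^2=1$, and $\delta\bar\delta$ is
positive at a place where $V$ is definite. Hence $\delta\in T(F)$.

The rational lift of $\gamma$ is $\delta^*$. The archimedean orbital integrals
of $\tf$ vanish on non-elliptic regular classes \cite{HC}, so $L_0$ is totally
real. Writing $\tau_L=\vol(T(F)\backslash T(\A))$, we get
\begin{equation}\label{E:J1}
J(\tf)=\sum_\gamma\tau_L\sum_{c\in C(L)}\prod_vO^*_{\delta,c}(\tf_v).
\end{equation}
Here $\gamma$ runs over the squares of admissible elements with $L_0$ totally
real, taken up to equality of characteristic polynomials, and $\delta$ is any
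square root of $\gamma$.

\emph{Step 2: the sum over square roots.}
Let $L_0$ be a product of $r$ fields. Class field theory gives an exact sequence
\begin{equation}\label{E:cft}
1\to C(L)\to\bigoplus_vC(L_v)\to\{\pm1\}^r\to1 .
\end{equation}
There are $2^r$ elements $\eps\in T(F)$ with $\eps^2=1$. The characters of the
last group in \eqref{E:cft} are
$$\kappa_\eps(c)=\prod_v\omega_v(N_\eps(c_v)).$$
The rational points $\delta_1$ and $(\delta\eps)_1$ of $U(L_1)$ have the same
square. So for $c=1$ the product over $v$ of the signs in \eqref{E:root} is $1$.
Therefore, for every adelic $c$,
$$\prod_vO^*_{\delta\eps,c_v}(\tf_v)=\kappa_\eps(c)\prod_vO^*_{\delta,c_v}(\tf_v).$$
For almost all $v$, the integral $O^*_{\delta,c_v}(\tf_v)$ is $1$ if $c_v=1$ and $0$
otherwise. We may thus sum over all adelic $c$, and then over $\eps$:
$$\sum_\eps\prod_vSO^*_{\delta\eps}(\tf_v)
=2^r\sum_{c\in C(L)}\prod_vO^*_{\delta,c}(\tf_v).$$
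On the right we have used the Hasse principle for hermitian spaces. The square
roots $\delta\eps$ have distinct characteristic polynomials, because $\gamma$
generates $L$. Now \eqref{E:J1}, \eqref{E:product} and the matching conditions
give
\begin{equation}\label{E:J2}
J(\tf)=\sum_\delta2^{-r}\tau_L\;\varphi_{v_0}(\delta)\prod_{v\ne v_0}SO_\delta(f_v).
\end{equation}
The sum is over the admissible $\delta$ with $L_0$ totally real. Only finitely
many terms are non-zero, since the eigenvalues of $\delta$ have bounded
denominators and absolute value one at infinity.

\emph{Step 3: the linear side.}
Because of the support at $W$, only admissible elements contribute to the trace
formulas of the groups $U(V')$. Adding these formulas, we get
$$I(f)=\sum_\delta\tau_L\,\varphi_{v_0}(\delta)\sum_{c\in C(L)}
\prod_{v\ne v_0}O_{\delta,c}(f_v),$$
with $\delta$ as in \eqref{E:J2}. In \eqref{E:cft} the group
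$C(L_{v_0})=\{\pm1\}^n$ maps onto $\{\pm1\}^r$. So each family $(c_v)_{v\ne v_0}$
comes from exactly $2^{n-r}$ elements of $C(L)$. The inner sum is therefore
$2^{n-r}\prod_{v\ne v_0}SO_\delta(f_v)$, and the theorem follows from
\eqref{E:J2}.
\end{proof}

\section{Proof of the main results}\label{S:proof}

\begin{proof}[Proof of Theorem~\ref{T:main} and Corollary~\ref{C:ram}]
We begin with uniqueness. A representation satisfying (1) and (2) is tempered
at the finite places, by \cite[Theorem 1.2]{Car}. The places of $E$ over $\Sigma$
have density one. By the Rankin--Selberg method, $\Pi$ is therefore determined
by its components at almost all of these places.

We turn to existence. Choose a finite set $Q\subset\Sigma$ such that the primes
over $Q$ generate the class group of $E$. Call a finite place bad if it divides
$2$, if the third condition of \S\ref{S:IJ} fails there, or if $\tp_v$ has no
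$K_v$-fixed vector. Let $S$ consist of $Q$ and the bad places outside $\Sigma$.
Let $W_0$ be the set of bad places in $\Sigma\setminus Q$.

At the real places, take for $\tf_v$ a matrix coefficient of $\tp_v$ as in
Proposition~\ref{P:real}. For $v\in S$, take $\tf_v=\tilde1_K$, where
$K\subset\UU^2$ is so small that the cover splits over $K$ and $\tp_v$ has a
$K$-fixed vector. Fix matching functions $f_v$ for $v\in S$. For each
$v\in\Sigma\setminus Q$ choose $w\mid v$, and choose $\chi_v\in\Exp(\tp_v)$ as in
Lemma~\ref{L:exp}.

Let $W$ be a non-empty finite set with $W_0\subset W\subset\Sigma\setminus Q$. We
apply Theorem~\ref{T:trace} with $\tf_v=\tf_{a_v}$ for $v\in W$. The level and the
archimedean type do not depend on $a=(a_v)$. So by Proposition~\ref{P:elem}, both
sides are fixed finite linear combinations of characters, evaluated at $a$.

At each place outside $W$, the trace of $\tf_v$ is non-negative on every
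irreducible unitary genuine representation, and positive on $\tp_v$. Hence
$\otimes_{v\in W}\chi_v$ has a positive coefficient in $J(\tf)$. Distinct
characters are linearly independent on the semigroup $\prod_WA^+$, so this
character occurs in $I(f)$. Thus there are $V'\in\mathcal V$ and an automorphic
representation $\pi$ of $U(V')(\A)$ such that
$$\tr\pi_v(f_v)\ne0\quad(v\notin W),\qquad
\chi_v\in\Exp(\pi_v\otimes\mu_w^{n-1})\quad(v\in W).$$

The highest weights of the $\xi_v$ are regular. So $\pi_\infty$ is a discrete
series with the infinitesimal character of $\otimes\xi_v$ \cite{VZ}, and
Theorem~\ref{T:BC} applies. In particular $\pi_v$ is tempered for $v\in W$. Write
$\chi_v=\prod|a_i|^{s_i}$. Casselman's criterion gives $\mathrm{Re}\,s_1\ge0$ and
$\sum\mathrm{Re}\,s_i=0$. The real parts are non-decreasing, so they all vanish.
Thus $\chi_v$ is unitary, and $\tp_v$ is tempered. The unitary principal series of
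$GL_n$ are irreducible, and so
\begin{equation}\label{E:match}
\pi_v\otimes\mu_w^{n-1}\cong\Sh_w(\tp_v),\qquad v\in W .
\end{equation}

By \eqref{E:match}, $\pi_v$ is unramified for $v\in W\setminus W_0$. So $\pi$ has a
vector fixed by a compact open subgroup which does not depend on $W$. Its
infinitesimal character is also fixed. Hence $(V',\pi)$ lies in a finite set
independent of $W$. Letting $W$ increase, we find a single $\pi$ which satisfies
\eqref{E:match} for all $v\in\Sigma\setminus Q$. Put
$$\Pi=BC(\pi)\otimes\mu^{n-1}.$$
It satisfies (1) by Theorem~\ref{T:BC} and (2) by Proposition~\ref{P:real}. It
satisfies (3) outside $Q$, since replacing $w$ by $\bar w$ dualizes both sides.

Finally, repeat the argument with a set $Q'$ disjoint from $Q$. By uniqueness we
obtain the same $\Pi$. So (3) and the temperedness of $\tp_v$ hold on $Q$ as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:gal}]
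Write $\Pi=\boxplus\Pi_i$, with $\Pi_i$ on $GL_{n_i}$. By (2), the representation
$\Pi_i\otimes\mu^{1-n_i}$ is regular algebraic and conjugate self-dual. By
\cite{CH} there is a Galois representation whose Frobenius eigenvalues are the
Satake parameters of $\Pi_i\otimes(\mu|\cdot|^{1/2})^{1-n_i}$. The Hecke character
$\mu|\cdot|^{1/2}$ is algebraic. Twist by its $(n_i-1)$-st power and take the sum
over $i$.
\end{proof}

\section{The local identities}\label{S:local}

\subsection{Real places}

\begin{proof}[Proof of Proposition~\ref{P:real}]
Let $\Theta$ be the character of $\tp$. By \cite{HC}, the orbital integral of
$\tf$ at a regular element $x$ is $\overline{\Theta(x)}$ if $x$ is elliptic, and
zero otherwise. Let $\delta=\exp X$ lie in the compact diagonal torus. Then
$\delta^*$ is the exponential of $2X$ in $\tG$. Let $W_K$ be the Weyl group of a
maximal compact subgroup. The character formula gives
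$$\Theta(\delta^*)=\pm\frac{\sum_{s\in W_K}\sgn(s)\,\delta^{2s\lambda}}
{\prod_{a<b}(\delta_a/\delta_b-\delta_b/\delta_a)} .$$
The left side depends only on $\delta$, so $2\lambda\in\Z^n$. The denominator is
$$(\det\delta)^{1-n}R(\delta)\prod_{a<b}(\delta_a-\delta_b).$$
The classes $\delta_c$ are the permutations of $\delta$ modulo $W_K$. Summing over
them replaces $W_K$ by the symmetric group $S_n$.

All the $P_k$ are real, and the forms $\Tr(\zeta x^2)$ are indefinite. So
$h_k=1$. Since $R/\bar R=(\det\delta)^{n-1}$, we have
$\overline{\Delta(\delta)}=R(\delta)(\det\delta)^{-(n-1)(l+1)/2}$. Therefore
$$\overline{\varphi(\delta)}=\pm(\det\delta)^{(n-1)(1-l)/2}\,
\frac{\sum_{s\in S_n}\sgn(s)\,\delta^{2s\lambda}}{\prod_{a<b}(\delta_a-\delta_b)} .$$
This is Weyl's formula for $\pm\tr\xi(\delta)$. The coordinates of $2\lambda$
differ by at least $2$, so the highest weight is regular.
\end{proof}

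\subsection{The unit element}

\begin{proof}[Proof of Proposition~\ref{P:unit}]
We may assume that $p$ is large, that $E/F$ and $\mu$ are unramified, and that
$K$ is the stabilizer of a self-dual lattice, with splitting $\spl$. Both sides
vanish unless $\delta$ lies in the maximal compact subgroup of $T$, so assume
that it does.

The space $L_c$ is isomorphic to $V$ exactly when it contains a self-dual
lattice. Such lattices form one orbit under $G$. By conjugating $\spl$ we obtain
a splitting $\spl_\Lambda$ over the stabilizer of each of them. Then
\begin{equation}\label{E:count}
SO_\delta(1_K)=\sum_c\sum_{\delta\Lambda=\Lambda}\frac1{\vol T_\Lambda},\qquad
SO^*_\delta(\tilde1_K)=\sum_c\sum_{\delta^2\Lambda=\Lambda}
\frac{\sgn\Lambda}{\vol T_\Lambda}.
\end{equation}
Here $\Lambda$ runs over the self-dual lattices in $L_c$ modulo $T$, the group
$T_\Lambda$ is its stabilizer, and $\sgn\Lambda=\delta^*/\spl_\Lambda(\delta^2)$.

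\emph{Step 1: decomposition into blocks.}
Write $\delta=su$ in $T$, where $s$ has finite order prime to $p$ and $u$ is
topologically unipotent. Put $t=s^2$. A lattice is stable under $\delta$ exactly
when it is stable under $s$ and $u$. It is stable under $\delta^2$ exactly when it
is stable under $t$ and $u$. As $u$ is a square in $T$, we have
$\delta^*=s^*u^*$. Hence $\sgn\Lambda=s^*/\spl_\Lambda(t)$.

We have $E[t]=E\otimes\prod F_j$, with $F_j/F$ unramified, and $\OO_E[t]$ is the
maximal order. Accordingly $L$, $T$, $c$ and the $t$-stable self-dual lattices
decompose into blocks indexed by $j$.

Choose an eigenvalue $\tau_j$ of $t$ in the $j$-th block, and a square root $r_j$
of $\tau_j$. The Galois group $\Gamma_j$ of $F_j$ is the stabilizer of the set
$\{a:t_a=\tau_j\}$. This set is the union of the two sets
$\Omega_j^\pm=\{a:s_a=\pm r_j\}$. By \eqref{E:galois}, the formula
$$\sigma(r_j)=\theta_j(\sigma)\,r_j^{\omega(\sigma)}$$
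defines an unramified character $\theta_j:\Gamma_j\to\{\pm1\}$. An element
$\sigma$ preserves or exchanges the sets $\Omega_j^\pm$ according to the sign of
$\theta_j(\sigma)$.

On the $j$-th block, the centralizers of $t$ and $s$ form a pair over $F_j$ as in
Theorem~\ref{T:FL} (up to an inner twist of $\mathsf H$ in type 3). The type is
$1$, $2$, $3$ or $4$ according as $(\omega,\theta_j)$ takes the value $(+,+)$,
$(-,-)$, $(-,+)$ or $(+,-)$ on the Frobenius element of $F_j$. In each case
$\eta_j$ is the value of $\omega\theta_j$ on Frobenius. Let $q_j$ be the residue
cardinality of $F_j$, and put
$$\rho_j=\val\prod_{a\in\Omega_j^+,\ b\in\Omega_j^-}(u_a-u_b).$$

\emph{Step 2: the sign of a lattice.}
In types 1 and 3, $r_j$ defines an element of norm one in $E\otimes F_j$. Let
$r\in T$ equal $r_j$ on these blocks and $s$ on the others. Then $r^2=t$, and
$s=r\eps$ with $\eps^2=1$. By \eqref{E:root},
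$$s^*=z(r,\eps)\,\omega(\det L_c^-)\,r^* .$$
If $c$ generates the inverse different of $L_0/F$, then $\Lambda=\OO_L$ is
self-dual. In that case $s^*=\spl_\Lambda(t)=r^*$, and $L_c^-$ contains a self-dual
lattice. So $z(r,\eps)=1$.

Now let $c$ be arbitrary, and let $\Lambda$ be self-dual and $t$-stable. There is
also a self-dual $r$-stable lattice $\Lambda_0$, which we construct block by
block. In types 1 and 3 keep the block of $\Lambda$. In type 2 the two
eigenspaces of $s$ are dual Lagrangians; take a lattice in one and its dual in
the other. In type 4 take a lattice over the integers of the quadratic
extension generated by $s$.

On each block the self-dual lattices form one orbit. So $\Lambda=g\Lambda_0$ with
$g$ in the centralizer $G_t$. We have $\spl_{\Lambda_0}(t)=r^*$, and therefore
$\spl_\Lambda(t)=[g,t]r^*$. Thus
\begin{equation}\label{E:sgn}
\sgn\Lambda=\omega(\det L_c^-)\,[g,t].
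\end{equation}

The character $[\cdot,t]$ of $G_t$ is trivial on the stabilizer of $\Lambda_0$. By
the Cartan decomposition it is determined by its values at the elements
$y(\varpi)$, where $\varpi$ is a uniformizer and $y$ is an $F$-rational
cocharacter of one block. We use \eqref{E:comm}. The factor
$(\det t)^{\sum y_a}$ may be dropped: if $E$ is a field then $\sum y_a=0$, and if
$E$ is split then $\det t=(\det s)^2$ is a square in $F$.

Let $m$ be the sum of the weights of $y$ on the $\tau_j$-eigenspace. On a unitary
block $m=0$, and the commutator is trivial. On a general linear block
$\tau_j\in F_j$ and $m=\val\det y(\varpi)$, and we get
$$[y(\varpi),t]=(\varpi,N_{F_j/F}\tau_j)^m=(\varpi,\tau_j)_{F_j}^m .$$
This is $1$ in type 1 and $(-1)^m$ in type 4.

A block of type 1 contributes trivially to $\omega(\det L_c^-)$, since its
eigenspaces contain self-dual lattices. For a block of type 3 the degree
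$[F_j:F]$ is odd, so its contribution is $(-1)^{\val\det}$ computed over $F_j$.
Hence \eqref{E:sgn} is the product of the weights of Theorem~\ref{T:FL}. Both
sums in \eqref{E:count} are products over the blocks, and that theorem gives
\begin{equation}\label{E:FL1}
SO^*_\delta(\tilde1_K)=SO_\delta(1_K)\prod_j(\eta_jq_j)^{\rho_j}.
\end{equation}

\emph{Step 3: the transfer factor.}
The sum $\delta_a+\delta_b$ is a unit unless $s_a=-s_b$. So
$|N_{E/F}R|^{1/2}=\prod q_j^{-\rho_j}$. Let $P_k$ correspond to the orbit of
$\{a,b\}$, and let $\varpi_k$ be a uniformizer of $P_k$. Since
$\zeta/\bar\zeta=\delta_a\delta_b$ is a unit, $\zeta$ is $\varpi_k^{\nu_k}$ times a
unit of $E\otimes P_k$, for some $\nu_k\ge0$.

The form $\Tr(\zeta x^2)$ is $\varpi_k^{\nu_k}$ times a unimodular form. Its
determinant is $d\zeta\bar\zeta$ modulo squares. Hence
$h_k=(\varpi_k,-d\zeta\bar\zeta)_{P_k}^{\nu_k}$. The contribution of $P_k$ to
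$\mu(R)$ is $(\varpi_k,d)_{P_k}^{\nu_k}$. So $P_k$ contributes to \eqref{E:Delta}
the sign
$$(\varpi_k,-\zeta\bar\zeta)_{P_k}^{\nu_k}.$$

If $\nu_k>0$, we may take $a\in\Omega_j^+$ and $b\in\Omega_j^-$ for some $j$. Then
$P_k\supset F_j$, and
$$-\zeta\bar\zeta=\bigl((u_a/u_b)^{1/2}-(u_b/u_a)^{1/2}\bigr)^2,$$
with topologically unipotent square roots. By \eqref{E:galois}, the Galois group
of $P_k$ acts on the expression in brackets through $\omega\theta_j$. The sign is
therefore $\eta_j^{f_k\nu_k}$, where $f_k$ is the residue degree of $P_k/F_j$. The
numbers $f_k\nu_k$ belonging to the $j$-th block add up to $\rho_j$. Thus
$$\Delta(\delta)=\prod_j(\eta_jq_j)^{-\rho_j}.$$
Together with \eqref{E:FL1}, this proves the proposition.
\end{proof}

\subsection{Functions supported near the identity}

\begin{proof}[Proof of Proposition~\ref{P:small}]
Squaring is an equivariant homeomorphism from $\UU$ to the open and closed set
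$\UU^2$. Its inverse is given by the binomial series. Put $\phi(u)=\tf(u^*)$ on
$\UU$ and $\phi=0$ elsewhere. Then $\phi\in C_c^\infty(G)$.

If $\delta^2\notin\UU^2$, then $SO^*_\delta(\tf)=0$. Otherwise $\delta=\eps u$ in a
unique way, with $u\in T\cap\UU$ and $\eps^2=1$. Let $b$ be the multiplicity of the
eigenvalue $-1$ of $\eps$. Since $u$ is a square in $T$, Lemma~\ref{L:inv} gives
$$SO^*_\delta(\tf)=z_b\sum_c\omega(\det L_c^-)\,O_{u,c}(\phi).$$

We compute $\Delta(\delta)$. On a pair $\{i,j\}$ with $\eps_i=\eps_j$, the element
$\zeta$ is $2\eps_i$ times a square. The corresponding form comes from a fixed
form over $F$, so the product of these $h_k$ depends only on $b$. On a pair with
$\eps_i=-\eps_j$, the element $\zeta(u_iu_j)^{-1/2}$ has trace zero, and
$(u_iu_j)^{1/2}$ is a square in $E\otimes P_k$. The form is then isotropic, and
$h_k=1$. Finally, $R(\delta)$ is the product of $R_0$, a constant depending on
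$b$, and an element close to $1$. So $\Delta(\delta)$ equals
$|N_{E/F}R_0|^{1/2}\mu(R_0)$ up to a constant depending on $b$.

As $U(V')$ is quasi-split, we can write $V'=V^+\oplus V^-$ with $\dim V^-=b$ and
$H=U(V^+)\times U(V^-)$ quasi-split. By Theorem~\ref{T:transfer} there is
$\phi_b\in C_c^\infty(H\cap\UU)$ such that
$SO_u(\phi_b)=\Delta(\eps u)SO^*_{\eps u}(\tf)$.

Regard $\eps$ as the element $(1,-1)$ of $H$. The map
$$U(V')\times(H\cap\UU)\to U(V'),\qquad(g,u)\mapsto g^{-1}\eps ug,$$
is a submersion, and its fibres are the orbits of $H$. By Harish-Chandra descent
there is a function $f_b\in C_c^\infty(U(V'))$, supported in its image, whose
orbital integral at $\eps u$ equals that of $\phi_b$ at $u$. Then
$f=\sum_{b=0}^nf_b$ matches $\tf$.
\end{proof}

\subsection{Elementary functions}

\begin{proof}[Proof of Proposition~\ref{P:elem}]
Let $\mathcal I$ be the standard Iwahori subgroup, and put
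$D(a)=\prod_{i<j}|a_i/a_j|$. Define
$$f_a(g)=\frac{D(a)^{1/2}}{\vol\mathcal I}\,\mu_w(\det g)^{n-1}\,
1_{\mathcal Ia\mathcal I}(g).$$
Let $\tf_a$ be the genuine function which is supported over
$\mathcal Ia^2\mathcal I$, is invariant on both sides under $\spl(\mathcal I)$, and
has $\tf_a(a^\natural)=D(a)/\vol\mathcal I$. It is well defined, because
$a^\natural$ commutes with $\widetilde A$ and splittings over pro-$p$ groups are
unique.

For $a\in A^+$, every element of $\mathcal Ia\mathcal I$ is conjugate under
$\mathcal I$ to an element of $aA_0$ (see \cite{Cas,L1}). This gives the statement
on supports. Distinct elements of $A^+$ are not conjugate. So for $b\in aA_0$ we
have $g^{-1}bg\in\mathcal Ia\mathcal I$ exactly when $g\in A\mathcal I$. The same
holds with $a^2$ in place of $a$.

Hence $SO_\delta(f_a)$ and $SO^*_\delta(\tf_a)$ both vanish unless $\delta$ is
conjugate to some $b\in aA_0$. For such $b$ we have
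$b^\natural\in a^\natural\spl(A_0)$, and so
$$SO_b(f_a)=D(a)^{1/2}\mu_w(\det b)^{n-1},\qquad
SO^*_b(\tf_a)=D(a)\prod_{i<j}(b_i,b_j).$$
The binary form attached to $\{i,j\}$ is
$\langle b_i+b_j,\ b_i^{-1}+b_j^{-1}\rangle$. Its Hasse invariant is
$(b_i+b_j,-b_ib_j)=(b_i,b_j)$. The two components of $R(b)$ have ratio
$(\det b)^{n-1}$. Therefore
$$\Delta(b)=D(a)^{-1/2}\mu_w(\det b)^{n-1}\prod_{i<j}(b_i,b_j),$$
and the functions match.

Let $e$ be the projection onto the vectors fixed by $\spl(\mathcal I)$. The double
coset $\mathcal Ia^2\mathcal I$ consists of $D(a)^{-2}$ cosets, so
$$\tp(\tf_a)=D(a^2)^{-1/2}\,e\,\tp(a^\natural)\,e .$$
By Jacquet's lemma, the image of $e$ maps onto the $A_0$-fixed part of the
Jacquet module. This map carries $e\,\tp(a^\natural)\,e$ to $a^\natural$, and that
operator is nilpotent on its kernel \cite{Cas}. The proof uses only the Iwahori
factorization, so it applies to the cover. This gives the formula for
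$\tr\tp(\tf_a)$. The formula for $\tr\pi(f_a)$ is proved in the same way.
\end{proof}

\end{document}
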